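\documentclass[reqno,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\GL}{GL}

\title{Rational points on cubic threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

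\begin{document}

\begin{abstract}
We prove that every smooth cubic threefold over $\QQ$ has $O_\eps(B^{8/3+\eps})$ rational points of height at most $B$, and that every smooth cubic fourfold has $O_\eps(B^{40/11+\eps})$. Both estimates are uniform in the coefficients and save a power of $B$ over the dimension growth bound. They are deduced from a version of the determinant method, valid in every dimension, that leaves only the points on subvarieties of small degree whose linear span has small height.
\end{abstract}

\maketitle

\section{Introduction}

Write $H(x)$ for the Euclidean length of a primitive integer vector $\bm{x}$ representing a point $x\in\PP^N(\QQ)$, and for a variety $X\subset\PP^N$ put
\[
N_X(B)=\#\{x\in X(\QQ)\colon H(x)\le B\}.
\]
If $X\subset \PP^{n+1}$ is a smooth cubic hypersurface of dimension $n\ge3$, then its anti-canonical bundle is $\cO_X(n-1)$. The linear growth conjecture of Batyrev and Manin~\cite{BM} therefore leads one to expect that
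\begin{equation}\label{Eq:Conj}
N_X(B)=O_{X,\eps}(B^{n-1+\eps}).
\end{equation}
For hypersurfaces defined over a finite field $\FF_q$ of characteristic greater than $3$, Glas~\cite{Glas} proves the analogue of \eqref{Eq:Conj} over $\FF_q(t)$ whenever $q^\eps\ge27$. He obtains similar results for del Pezzo surfaces, and Tanimoto~\cite{Tanimoto} extends them to cubic and quartic del Pezzo fibrations in large characteristic. These arguments count points on moduli spaces of curves and have no counterpart over $\QQ$.

Over $\QQ$, the hardest cases are those of small dimension, where the circle method gives little. The dimension growth conjecture asserts that $N_X(B)\ll B^{n+\eps}$. It is known for smooth cubic hypersurfaces, see \cite{Browning,BHB,SalbergerPLMS} and, for recent work in degree three, \cite{DG3}. As far as we know, no smaller exponent is available for all smooth cubic threefolds. Our main result provides one.

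\begin{theorem}\label{Th:Main}
Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface over $\QQ$. Then
\[
N_X(B)=\begin{cases}
O_\eps(B^{8/3+\eps})&\text{if }n=3,\\
O_\eps(B^{40/11+\eps})&\text{if }n=4,
\end{cases}
\]
where the implied constants do not depend on $X$.
\end{theorem}

This falls short of the exponents $2$ and $3$ in \eqref{Eq:Conj}, which remain open. It should be compared with the following results. The circle method with a Kloosterman refinement, as developed by Heath-Brown~\cite{HBten}, is limited to the exponent $3(n+1)/4$ in the absence of hypotheses on $L$-functions. This is $3$ for threefolds and $15/4$ for fourfolds. For diagonal forms, Hua's lemma gives the exponents $11/4$ and $7/2$. The first is improved by Theorem~\ref{Th:Main}, while the second is not. Verzobio~\cite{Verzobio} has improved on dimension growth for smooth hypersurfaces of degree at least $6$. For cubic surfaces, Salberger~\cite{SalbergerCubic} obtains the exponent $12/7$ outside the lines.

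Theorem~\ref{Th:Main} comes from an estimate for arbitrary varieties. Given an irreducible variety $Y\subset\PP^N$ of dimension $r\ge1$ and degree $d$, we set
\begin{equation}\label{Eq:Beta}
\beta(Y)=\begin{cases}
\dfrac{2r+3}{2r+2}&\text{if $r\ge2$ and $Y$ is a cubic hypersurface in its linear span},\\[2ex]
\dfrac{r}{r+1}\,d^{1/r}&\text{otherwise}.
\end{cases}
\end{equation}
The height $H(\Lambda)$ of a rational linear subspace $\Lambda\subset\PP^N$ is the height of its Pl\"ucker point.

\begin{definition}\label{Def:Exc}
Let $X\subset\PP^N$ be an irreducible variety over $\QQ$. Let $Y\subset X$ be an irreducible subvariety over $\QQ$ of dimension $r\ge1$, whose linear span $\Lambda$ has dimension $m$. We call $Y$ \emph{$B$-exceptional} if $\beta(Y)<\beta(X)$, the space $\Lambda$ is spanned by rational points of height at most $B$, and
\[
H(\Lambda)\le B^{\,m+1-(2m-r)/\beta(X)}.
\]
\end{definition}

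\begin{theorem}\label{Th:General}
Let $X\subset\PP^N$ be an irreducible variety over $\QQ$ of dimension $n\ge1$ and degree $d$. The number of $x\in X(\QQ)$ with $H(x)\le B$ that lie on no $B$-exceptional subvariety is
\[
O_{N,d,\eps}\bigl(B^{n/\beta(X)+\eps}\bigr).
\]
\end{theorem}

When $X$ is a surface, the exponents $3/\sqrt d$ and $12/7$ that occur here are Salberger's~\cite{SalbergerPLMS,SalbergerCubic}. His results are the closest precedent for ours, and we use several known ideas. We work with Heath-Brown's $p$-adic form~\cite{HBannals} of the determinant method of Bombieri and Pila~\cite{BP}. Measuring the divisibility of the determinant by an average order of vanishing is Salberger's idea, and the same average is studied by McKinnon and Roth~\cite{MR}. The device of comparing the auxiliary hypersurfaces attached to neighbouring squarefree moduli is also due to Salberger, see \cite{SalbergerPLMS} and \cite{HBsums}.

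In higher dimensions the method has to be applied repeatedly, to subvarieties produced at earlier stages, without enlarging the modulus by much. The difficulty is that these subvarieties depend on the modulus and may be very singular modulo its prime factors. We deal with this by taking the modulus to be a product of many random primes. If the subvariety attached to a point does not change when any one prime is omitted, then it is independent of each prime separately, and so it is unlikely to have bad reduction at the point. If it does change, then the point lies on a variety of smaller dimension.

On a smooth cubic threefold or fourfold, the exceptional subvarieties are lines, conics, planes and quadric surfaces. They may cover $X$, so they cannot simply be removed, but the height condition in Definition~\ref{Def:Exc} controls their contribution. It would be interesting to know whether the exponents in Theorem~\ref{Th:Main} can be lowered by applying the method to a suitable bundle over $X$.

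\section{Orders of vanishing}\label{Se:Orders}

Varieties are reduced closed subschemes of $\PP^N$ over $\overline\QQ$, and irreducibility is always meant over $\overline\QQ$.

Let $Y\subset\PP^N$ be an irreducible variety of dimension $r\ge1$ and degree $d$, and let $x$ be a smooth point of $Y$. We write $R_D$ for the degree $D$ part of the homogeneous coordinate ring of $Y$, and $R_D^{j}\subset R_D$ for the subspace of forms vanishing to order at least $j$ at $x$ on $Y$. Put
\[
h_D=\dim R_D\quad\text{and}\quad w_D=\sum_{j\ge1}\dim R_D^j .
\]
The orders of vanishing of the elements of any basis of $R_D$ add up to at most $w_D$, with equality for a basis adapted to the filtration. If $Y$ spans a linear space of dimension $m$, then $h_1=m+1$, $\dim R_1^1=m$ and $\dim R_1^2=m-r$. Hence
\begin{equation}\label{Eq:w1}
w_1\ge 2m-r .
\end{equation}
For large $D$ we have the following estimate, which explains the definition \eqref{Eq:Beta}.

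\begin{proposition}\label{Prop:Orders}
There is a constant $c$, depending only on $r$ and $d$, such that
\[
w_D\ge(\beta(Y)D-c)\,h_D\quad\text{for all }D\ge d.
\]
\end{proposition}

\begin{proof}
We begin with the second case of \eqref{Eq:Beta}. As $x$ is smooth, the codimension of $R_D^j$ in $R_D$ is at most $\binom{j+r-1}{r}\le (j+r-1)^r/r!$. Writing $\tau=(r!\,h_D)^{1/r}$, we obtain
\[
w_D\ge\int_r^\infty\max\Bigl(0,\,h_D-\frac{u^r}{r!}\Bigr)\,du\ge\Bigl(\frac{r}{r+1}\,\tau-r\Bigr)h_D .
\]
If $Y\neq\PP^N$, a general linear projection maps $Y$ birationally onto a hypersurface of degree $d$ in $\PP^{r+1}$, whose coordinate ring embeds into that of $Y$. So in all cases
\[
h_D\ge\sum_{i=0}^{d-1}\binom{D-i+r}{r}\ge \frac{d\,(D-d)^r}{r!}.
\]
Thus $\tau\ge d^{1/r}(D-d)$, which suffices.

Now let $Y\subset\PP^{r+1}$ be a cubic hypersurface with $r\ge2$. In suitable coordinates $x_0,y,z_1,\dots,z_r$ we have $x=(1:0:\cdots:0)$, and $Y$ is defined by
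\[
F=x_0^2y+x_0f_2+f_3,
\]
where $f_i$ is a form of degree $i$ in $y,z_1,\dots,z_r$. For every pair $(f_2,f_3)$, the scheme $V(F)$ is a cubic hypersurface that is smooth at $x$. The degree $D$ parts of the rings $R=\overline\QQ[x_0,y,z_1,\dots,z_r]/(F)$ therefore form a vector bundle over the affine space of all pairs, as do the rings $\cO_{V(F),x}/\mathfrak m_x^j$. The space $R_D^j$ is the kernel of a map between the fibres of these bundles, so its dimension is upper semicontinuous. It is thus enough to prove the inequality for a dense open set of pairs.

Accordingly, we may assume that the $r+1$ forms $y,f_2,f_3,z_3,\dots,z_r$ have no common zero in $\PP^r$. Put $g=x_0y+f_2$, so that $F=x_0g+f_3$. Then the $r+1$ forms
\begin{equation}\label{Eq:Parameters}
x_0,\quad y,\quad g,\quad z_3,\ \dots,\ z_r
\end{equation}
have no common zero on $V(F)$. Since $R$ is Cohen--Macaulay, it is a free module over the polynomial ring that they generate. A comparison of Hilbert series shows that the degrees of a homogeneous basis have generating function $(1+T)(1+T+T^2)$, so they are at most $3$. Hence $R_D$ has a basis consisting of the products $bM$, where $b$ runs over this module basis and $M$ runs over the monomials in \eqref{Eq:Parameters} that have degree $D-\deg b$ as forms.

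In the chart $x_0=1$ of $V(F)$ we have $y=-f_2-f_3$ and $g=-f_3$. So $y$ vanishes to order at least $2$ at $x$, the quadratic form $g$ vanishes to order at least $3$, and each $z_i$ vanishes to order at least $1$. Counting lattice points in a simplex shows that, on average over the monomials of degree $E$, the exponent of each linear form in \eqref{Eq:Parameters} is $E/(r+1)+O_r(1)$, and the exponent of $g$ is $E/(2r+2)+O_r(1)$. It follows that
\[
\frac{w_D}{h_D}\ge\frac{D}{r+1}\Bigl(2+\frac32+(r-2)\Bigr)-O_r(1)=\frac{2r+3}{2r+2}\,D-O_r(1).\qedhere
\]
\end{proof}

\section{Counting rational points in residue classes}\label{Se:Classes}

Two points of $\PP^N(\QQ)$ are \emph{congruent} modulo a squarefree integer $s$ if they have the same image in $\PP^N(\FF_p)$ for every $p\mid s$. Let $Y$ be an irreducible variety over $\QQ$ of dimension $r$ and degree $d$. The fibre over $p$ of its closure in $\PP^N_\ZZ$ has pure dimension $r$ and degree $d$. Applying \cite[Proposition~2.1]{Glas} to the affine cone over this fibre, we find that
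\begin{equation}\label{Eq:Classes}
Y(\QQ)\text{ meets at most }2dp^r\text{ congruence classes modulo }p .
\end{equation}

\begin{definition}
Let $x\in Y(\QQ)$. A prime $p$ is \emph{good} for $(Y,x)$ if there are $N-r$ forms with integer coefficients that vanish on $Y$ and whose gradients at $\bm x$ are linearly independent modulo $p$.
\end{definition}

The first lemma follows an argument of Heath-Brown~\cite[Theorem~4]{HBannals}. It is the reason why our estimates do not depend on the coefficients of $X$.

\begin{lemma}\label{Le:Good}
Let $Y\subset\PP^N$ be an irreducible variety of degree at most $\delta$. Let $M\ge2$ and let $\cS$ be a set of rational points on $Y$ of height at most $M$. Then one of the following holds.
\begin{enumerate}[(i)]
\item Some form of degree $\delta$ vanishes on $\cS$ but not on $Y$.
\item The variety $Y$ is defined over $\QQ$. For each $x\in\cS$ that is smooth on $Y$, there is a positive integer $\Delta(Y,x)\le M^{O_{N,\delta}(1)}$ such that every prime not dividing $\Delta(Y,x)$ is good for $(Y,x)$.
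\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the space of forms of degree $\delta$ vanishing on $Y$. By considering the hypersurfaces that are cones over $Y$, as in the proof of \cite[Theorem~1]{Mumford}, one sees that the zero locus of $W$ is $Y$ and that the gradients of its elements span a space of dimension $N-\dim Y$ at every smooth point.

If (i) fails, then $W$ is the kernel of the matrix obtained by evaluating the monomials of degree $\delta$ at the points of $\cS$. By Cramer's rule it has a basis of integer forms with coefficients of size $M^{O(1)}$. We take $\Delta(Y,x)$ to be the absolute value of a non-zero minor of size $N-\dim Y$ in the Jacobian matrix of this basis at $\bm x$.
\end{proof}

\begin{lemma}\label{Le:Div}
Let $Y\subset\PP^N$ be an irreducible variety over $\QQ$ of dimension $r\ge 1$, let $x\in Y(\QQ)$ be smooth, and let $s$ be a product of distinct primes that are good for $(Y,x)$. Let $o_1\le\dots\le o_{h_D}$ be the orders of vanishing at $x$ of a basis of $R_D$ adapted to the filtration. Suppose that $l\le h_D$ and that $y_1,\dots,y_l\in Y(\QQ)$ are congruent to $x$ modulo $s$. Then $s^{o_1+\dots+o_l}$ divides every $l\times l$ minor of the matrix of values of the monomials of degree $D$ at $\bm y_1,\dots,\bm y_l$.
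\end{lemma}

\begin{proof}
The integer forms of degree $D$ give a free abelian subgroup of $R_D$ of rank $h_D$. The subspaces $R_D^j$ are defined over $\QQ$ and meet it in saturated subgroups. It therefore has a basis of integer forms $G_1,\dots,G_{h_D}$ such that $G_i$ vanishes to order $o_i$ at $x$. On $Y$, every monomial is an integer linear combination of the $G_i$. By the Cauchy--Binet formula, it suffices to show that $p^{o_i}\mid G_i(\bm y)$ whenever $p\mid s$ and $y\in Y(\QQ)$ is congruent to $x$ modulo $p$.

Choose a coordinate of $\bm x$ that is prime to $p$ and work in the corresponding affine chart. Let $Z\supset Y$ be the scheme cut out by $N-r$ forms as in the definition of a good prime. By Euler's identity their gradients in this chart are still independent modulo $p$. The implicit function theorem gives $\phi\in\ZZ_p[[u_1,\dots,u_r]]^N$ with $\phi(0)=x$ that maps $(p\ZZ_p)^r$ onto the set of points of $Z(\ZZ_p)$ with the same reduction as $x$. Over $\QQ$, the scheme $Z$ is smooth of dimension $r$ at $x$, so it coincides with $Y$ near $x$. Hence the power series $G_i(\phi(u))\in\ZZ_p[[u_1,\dots,u_r]]$ has no terms of degree less than $o_i$. Its values on $(p\ZZ_p)^r$ are therefore divisible by $p^{o_i}$.
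\end{proof}

Before proving Theorem~\ref{Th:General}, we record a consequence for curves that is needed in the later sections.

\begin{corollary}\label{Cor:Curves}
Let $Y\subset\PP^N$ be an irreducible curve of degree $d\ge2$. Let $Q\ge2$ and $a\ge 1$, and let $\cS$ be a set of rational points on $Y$ of height at most $Q^a$. Suppose that, for any three non-collinear points $y_1,y_2,y_3\in\cS$, no integer greater than $Q^3$ divides $\bm y_1\wedge\bm y_2\wedge\bm y_3$. Then $\#\cS=O_{N,d,a}(Q)$.
\end{corollary}

\begin{proof}
In case (i) of Lemma~\ref{Le:Good} we have $\#\cS=O(1)$ by B\'ezout's theorem, so assume that we are in case (ii). We may ignore the $O(1)$ singular points of $Y$. Each $\Delta(Y,x)$ has $O(1)$ prime factors greater than $Q$. By Bertrand's postulate there is thus a set of $O(1)$ primes $p$ with $Q<p\ll Q$ that contains a good prime for each remaining $x\in\cS$.

Suppose that such a prime $p$ is good for $(Y,x)$. Since $Y$ is not a line, we may apply Lemma~\ref{Le:Div} with $D=1$ and $l=3$, and we have $o_1+o_2+o_3\ge3$. It follows that any three points of $\cS$ congruent to $x$ modulo $p$ are collinear, so there are at most $d$ such points. The result now follows from \eqref{Eq:Classes}.
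\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:General}]
Implied constants may depend on $N$, $d$ and $\eps$, and we may assume that $\eps<1$ and that $B$ is large in terms of them. Let $\cS$ be the set of points to be counted and put
\[
\beta=\beta(X),\qquad \sigma=\beta^{-1}+\eps,\qquad k=\lceil n/\eps\rceil .
\]
Let $\cP$ be the set of primes in $(B^{\sigma/k},2B^{\sigma/k}]$. For $I\subset\cP$ we write $s_I=\prod_{p\in I}p$, and we denote by $[x]_I$ the set of points of $\cS$ that are congruent to $x\in\cS$ modulo $s_I$. Note that $s_I\ge B^\sigma$ if $\#I\ge k$.

\medskip\noindent
\textit{Step 1: auxiliary forms.} We claim that for every $\delta$ there is an integer $D\ge\delta$, depending only on $\delta$, $N$, $d$ and $\eps$, with the following property for $B$ large in terms of these parameters. Let $Y\subset X$ be an irreducible subvariety over $\QQ$ of dimension $r\ge1$ and degree at most $\delta$. Let $x\in\cS$ be a smooth point of $Y$, and let $J\subset\cP$ consist of at least $k$ primes, all good for $(Y,x)$. Then some form of degree at most $D$ vanishes on $[x]_J\cap Y$ but not on $Y$.

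Suppose first that $\beta(Y)\ge\beta$. As $\sigma\beta=1+\eps\beta$, Proposition~\ref{Prop:Orders} lets us choose $D$ so that
\[
\sigma w_D\ge(1+\eps\beta/2)Dh_D .
\]
Consider the matrix of values of the monomials of degree $D$ at the points of $[x]_J\cap Y$. Its minors of size $h_D$ have absolute value at most $h_D!\,B^{Dh_D}$. By Lemma~\ref{Le:Div} they are divisible by $s_J^{w_D}\ge B^{\sigma w_D}$, so they vanish. The evaluation map on $R_D$ thus has a non-zero kernel, as required.

Suppose next that $\beta(Y)<\beta$. Let $\Lambda$ be the span of $Y$ and let $m=\dim\Lambda$. If no linear form has the required property, then $\Lambda$ is spanned by points $y_0,\dots,y_m\in[x]_J\cap Y$. By Lemma~\ref{Le:Div} and \eqref{Eq:w1}, the vector $\bm y_0\wedge\dots\wedge\bm y_m$ is divisible by $s_J^{2m-r}$. Therefore
\[
H(\Lambda)\le B^{m+1}s_J^{-(2m-r)}\le B^{m+1-(2m-r)/\beta}.
\]
So $Y$ is $B$-exceptional, contrary to $x\in\cS$. This proves the claim.

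\medskip\noindent
\textit{Step 2: lowering the dimension.} For $0\le j\le n$, for every $I\subset\cP$ of size $k+j$ and for every class $\cC=[x]_I$, we will construct a set $\cY(I,\cC)$ of irreducible subvarieties of $X$ such that:
\begin{enumerate}[(1)]
\item the set $\cY(I,\cC)$ has $O(1)$ members, each of degree $O(1)$ and of dimension at most $n-j$;
\item for each $x\in\cS$, the proportion of the sets $I$ of size $k+j$ for which $x$ lies on no member of $\cY(I,[x]_I)$ is $O(1/\#\cP)$.
\end{enumerate}
We say that $I$ \emph{covers} $x$ if $x$ lies on a member of $\cY(I,[x]_I)$. For $j=0$ we take $\cY(I,\cC)=\{X\}$.

Assume that the construction has been made for some $j<n$. Let $\delta=O(1)$ bound the degrees that occur at this stage, and let $D$ be given by Step~1. Let $J\subset\cP$ have size $k+j+1$ and let $\cC=[x]_J$. The set
\[
\cU=\bigcup_{p\in J}\cY\bigl(J\setminus\{p\},[x]_{J\setminus\{p\}}\bigr)
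\]
depends only on $J$ and $\cC$. We define $\cY(J,\cC)$ to consist of the irreducible components of the following varieties:
\begin{enumerate}[(a)]
\item the members of $\cU$ of dimension less than $n-j$;
\item the intersections of two distinct members of $\cU$ of dimension $n-j$;
\item the singular loci of the members of $\cU$;
\item for each $Y\in\cU$ such that some form of degree at most $D$ vanishes on $\cC\cap Y$ but not on $Y$, the zero locus on $Y$ of one such form.
\end{enumerate}
Property (1) follows from B\'ezout's theorem.

To verify (2), fix $x\in\cS$. Suppose that $J\setminus\{p\}$ covers $x$ for every $p\in J$, but that $J$ does not. By (a) and (b), exactly one member $Y$ of $\cU$ contains $x$, and it has dimension $n-j\ge 1$. Consequently
\begin{equation}\label{Eq:Persist}
Y\in\cY\bigl(J\setminus\{p\},[x]_{J\setminus\{p\}}\bigr)\quad\text{for every }p\in J .
\end{equation}
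By (c), the point $x$ is smooth on $Y$. We apply Lemma~\ref{Le:Good} to $Y$ and the set $\cS\cap Y$, with $M=B$. Case (i) is excluded by (d). So $Y$ is defined over $\QQ$, and we have an integer $\Delta(Y,x)\le B^{O(1)}$, which we choose once for each pair $(Y,x)$. By Step~1 and (d), some $p\in J$ is not good for $(Y,x)$, and hence divides $\Delta(Y,x)$.

In view of \eqref{Eq:Persist}, every $J$ that does not cover $x$ can therefore be written as $I\cup\{p\}$ with $\#I=k+j$, where either $I$ does not cover $x$, or $p\mid\Delta(Y,x)$ for some $Y\in\cY(I,[x]_I)$. The first alternative holds for a proportion $O(1/\#\cP)$ of the pairs $(I,p)$, by induction. In the second alternative, the set $I$ determines $O(1)$ integers $\Delta(Y,x)$ independently of $p$, and each has $O(1)$ prime factors greater than $B^{\sigma/k}$. So this too holds for a proportion $O(1/\#\cP)$ of the pairs. Each $J$ arises from exactly $k+j+1=O(1)$ pairs, and (2) follows.

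\medskip\noindent
\textit{Step 3: conclusion.} Take $j=n$. Since $\#\cP\to\infty$ with $B$, property (2) shows that some set $I$ of size $k+n$ covers at least half of the points of $\cS$. By (1), it covers only $O(1)$ points in each class modulo $s_I$. Using \eqref{Eq:Classes}, we obtain
\[
\#\cS\ll s_I^{\,n}\ll B^{n\sigma(1+n/k)}\le B^{n/\beta+O_N(\eps)}.
\]
The theorem follows on redefining $\eps$.
\end{proof}

\section{Lines on cubic hypersurfaces}\label{Se:Lines}

From now on $X\subset\PP^{n+1}$ is a smooth cubic hypersurface over $\QQ$ with $n\in\{3,4\}$, and no implied constant depends on $X$. We have $\beta(X)=9/8$ if $n=3$ and $\beta(X)=11/10$ if $n=4$. We will use Pila's theorem~\cite{Pila}, which states that
\begin{equation}\label{Eq:Pila}
N_Y(B)=O_{N,d,\eps}(B^{r+1/d+\eps})
\end{equation}
for every irreducible variety $Y\subset\PP^N$ over $\QQ$ of dimension $r$ and degree $d$.

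A point $u\in X$ is an \emph{Eckardt point} if the tangent hyperplane section $X\cap T_uX$ is a cone with vertex $u$. The geometric facts that we need are all standard.

\begin{lemma}\label{Le:Geometry}
The following statements hold.
\begin{enumerate}[(i)]
\item Every irreducible divisor on $X$ is the complete intersection of $X$ with a hypersurface. In particular, its degree is a multiple of $3$, and every hyperplane section of $X$ is irreducible of degree $3$.
\item The hypersurface $X$ contains $O(1)$ Eckardt points and $O(1)$ planes.
\item If $u\in X$ is not an Eckardt point, then the lines in $X$ through $u$ form a variety of pure dimension $n-3$ and degree at most $6$ in the space $\PP^n$ of all lines through $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Grothendieck--Lefschetz theorem. It shows that there are no planes when $n=3$. The finiteness of the set of planes when $n=4$ is proved in Starr's appendix to \cite{BHB}, and that of the set of Eckardt points in \cite[Section~2]{CoskunStarr}. These sets are the fibres of morphisms of finite type to the space of smooth cubic forms, so their cardinalities are bounded. This gives (ii).

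For (iii), move $u$ to $(1:0:\cdots:0)$ and write the equation of $X$ as $x_0^2y+x_0f_2+f_3$, as in Section~\ref{Se:Orders}. The lines through $u$ are given by $y=f_2=f_3=0$. The form $f_2$ is non-zero modulo $y$, because $u$ is not an Eckardt point. The form $x_0f_2+f_3$ is irreducible modulo $y$, by (i). Hence $f_2$ and $f_3$ are coprime modulo $y$.
\end{proof}

On a fourfold, infinitely many lines pass through each point, so we have to count the rational ones.

\begin{lemma}\label{Le:LinesThroughPoint}
Let $n=4$ and $1\le U\le V$. Let $u\in X(\QQ)$ be a point of height at most $U$ that is not an Eckardt point. There are $O(U^{1/3}V)$ lines in $X$ that join $u$ to another rational point of height at most $V$ and lie in no plane contained in $X$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\GL_6(\ZZ)$ with entries of size $(2U)^{O(1)}$ that sends $\bm u$ to the first standard basis vector. Let $\pi(\bm v)\in\ZZ^5$ consist of the last five coordinates of $\gamma\bm v$. The line joining $u$ to $v$ corresponds to the point $[\pi(\bm v)]\in\PP^4(\QQ)$, which has height $(2V)^{O(1)}$. By Lemma~\ref{Le:Geometry}(iii), the points to be counted lie on a curve of degree at most $6$. A line in this curve corresponds to a plane in $X$, so we only need to consider the irreducible components of degree at least $2$.

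Suppose that $[\pi(\bm v_1)]$, $[\pi(\bm v_2)]$ and $[\pi(\bm v_3)]$ are three non-collinear points of our set. An integer that divides the wedge product of their primitive representatives also divides $\pi(\bm v_1)\wedge\pi(\bm v_2)\wedge\pi(\bm v_3)$. As $\gamma$ is unimodular, it then divides $\bm u\wedge\bm v_1\wedge\bm v_2\wedge\bm v_3$. This vector is non-zero and has length at most $UV^3$. We may therefore apply Corollary~\ref{Cor:Curves} to each component with $Q=2U^{1/3}V$.
\end{proof}

An exceptional line contains a rational point whose height is much smaller than $B$. This allows us to bound the contribution of these lines in terms of the counting function of $X$ itself.

\begin{proposition}\label{Prop:Lines}
Let $\theta>2$ and suppose that $N_X(T)\le CT^\theta$ for all $T\ge1$. The number of rational points of height at most $B$ that lie on $B$-exceptional lines is
\[
\begin{cases}
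O_{C,\theta,\eps}\bigl(B^{7/3+\eps}+B^{(5\theta+8)/9+\eps}\bigr)&\text{if }n=3,\\
O_{C,\theta,\eps}\bigl(B^{10/3+\eps}+B^{(6\theta+18)/11+\eps}\bigr)&\text{if }n=4.
\end{cases}
\]
\end{proposition}

\begin{proof}
Let $L$ be a $B$-exceptional line. The integer vectors in the affine cone over $L$ form a lattice of rank $2$ and determinant $H(L)\le B^{2-1/\beta(X)}$. Choose a basis $\bm u,\bm v$ that attains its successive minima. Since $L$ is spanned by points of height at most $B$, we have
\[
H(u)\le H(v)\le B\quad\text{and}\quad H(u)H(v)\asymp H(L).
\]
Thus $L$ contains $O\bigl(B^2/(H(u)H(v))\bigr)$ rational points of height at most $B$. Moreover, $H(u)\ll B^{5/9}$ if $n=3$ and $H(u)\ll B^{6/11}$ if $n=4$.

If $u$ is an Eckardt point, then $L\subset X\cap T_uX$. By Lemma~\ref{Le:Geometry} and \eqref{Eq:Pila}, all such lines together contribute $O(B^{n-2/3+\eps})$, which is the first term in each estimate. We now consider the lines for which $u$ is not an Eckardt point. Below, $U$ and $V$ run over powers of $2$, with $U/2<H(u)\le U$ and $V/2<H(v)\le V$.

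\medskip\noindent
\textit{Case I: $n=3$.} At most six lines pass through $u$, so the contribution is
\[
\ll\sum_{U\ll B^{5/9}}U^\theta\cdot\frac{B^2}{U^2}\ll B^{2+5(\theta-2)/9}=B^{(5\theta+8)/9}.
\]

\medskip\noindent
\textit{Case II: $n=4$.} The planes in $X$ contain $O(B^3)$ rational points of height at most $B$. By Lemma~\ref{Le:LinesThroughPoint}, the lines that lie in none of these planes contribute
\[
\ll\sum_{U\ll B^{6/11}}\ \sum_{U\le V\le 2B}U^\theta\cdot U^{1/3}V\cdot\frac{B^2}{UV}
\ll B^{2+6(\theta-2/3)/11+\eps}=B^{(6\theta+18)/11+\eps}.\qedhere
\]
\end{proof}

\section{Conics and quadric surfaces}\label{Se:Quadrics}

It remains to treat the exceptional subvarieties other than lines.

\begin{proposition}\label{Prop:Others}
The number of rational points of height at most $B$ that lie on a $B$-exceptional subvariety other than a line is $O(B^{8/3})$ if $n=3$, and $O_\eps(B^{79/22+\eps})$ if $n=4$.
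\end{proposition}

\begin{proof}
We first list the irreducible subvarieties $Y$ with $\beta(Y)<\beta(X)$. A curve of degree at least $3$ has $\beta(Y)\ge3/2$. A surface of degree at least $3$ has $\beta(Y)\ge2/\sqrt3>9/8$. If $n=4$ and $Y$ is a threefold, then Lemma~\ref{Le:Geometry}(i) leaves two possibilities. Either $Y$ is a hyperplane section and $\beta(Y)=9/8>11/10$, or $Y$ has degree at least $6$ and $\beta(Y)\ge\frac34\,6^{1/3}>11/10$. So an exceptional subvariety is a line, a conic, a plane or a quadric surface. The last two do not occur when $n=3$.

If $n=4$, the planes in $X$ contribute $O(B^3)$, and this includes the conics that lie in them. Any other plane contains at most one conic of $X$. The plane of a $B$-exceptional conic has height at most $B^{3-3/\beta(X)}$. By a theorem of Schmidt~\cite{Schmidt}, there are $O(T^{n+2})$ rational planes of height at most $T$ in $\PP^{n+1}$. By Corollary~\ref{Cor:Curves} with $Q=2B$, each conic has $O(B)$ rational points of height at most $B$. These conics therefore contribute
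\[
\ll B^{1+(n+2)(3-3/\beta(X))}=\begin{cases}B^{8/3}&\text{if }n=3,\\ B^{29/11}&\text{if }n=4.\end{cases}
\]

Finally, let $n=4$ and let $Y$ be a $B$-exceptional quadric surface. Its span $\Lambda$ has dimension $3$ and height at most $B^{4/11}$. By Lemma~\ref{Le:Geometry}(i) we have $\Lambda\not\subset X$. Hence $\Lambda\cap X=Y\cup\Pi$ for a rational plane $\Pi$, and $\Lambda$ determines $Y$. There are $O(1)$ choices for $\Pi$. If $\bm w$ is the primitive Pl\"ucker vector of $\Pi$, then that of $\Lambda$ lies in $\bm w\wedge\ZZ^6$, which is a sublattice of rank $3$ in $\bigwedge^4\ZZ^6$. So there are $O(B^{12/11})$ choices for $\Lambda$. By \eqref{Eq:Pila}, the quadric surfaces contribute
\[
O(B^{12/11+5/2+\eps})=O(B^{79/22+\eps}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Main}]
Fix $n\in\{3,4\}$. Let $\theta_0$ be the infimum of the real numbers $\theta$ such that $N_X(B)=O_\theta(B^\theta)$ for all $B\geq 1$ and all smooth cubic hypersurfaces $X\subset\PP^{n+1}$ over $\QQ$. Trivially $\theta_0\le n+2$. The quantity $n/\beta(X)$ equals $8/3$ if $n=3$ and $40/11$ if $n=4$, so we have to show that $\theta_0\le n/\beta(X)$. We may assume that $\theta_0>2$.

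For every $\theta>\theta_0$, the hypothesis of Proposition~\ref{Prop:Lines} holds with a constant $C$ that is independent of $X$. We add the estimates of Theorem~\ref{Th:General}, Proposition~\ref{Prop:Lines} and Proposition~\ref{Prop:Others}, all of which are uniform in $X$. Letting $\theta\to\theta_0$ and $\eps\to0$, and noting that $79/22<40/11$, we obtain
\[
\theta_0\le\max\Bigl(\frac83,\ \frac{5\theta_0+8}{9}\Bigr)\quad\text{if }n=3,
\qquad
\theta_0\le\max\Bigl(\frac{40}{11},\ \frac{6\theta_0+18}{11}\Bigr)\quad\text{if }n=4 .
\]
The inequality $\theta_0\le(5\theta_0+8)/9$ forces $\theta_0\le2$, and the inequality $\theta_0\le(6\theta_0+18)/11$ forces $\theta_0\le18/5<40/11$. Hence $\theta_0\le8/3$ if $n=3$ and $\theta_0\le40/11$ if $n=4$.
\end{proof}

\end{document}
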